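\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, hyperref, enumerate}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\begin{document}
\title[The Hardy--Littlewood formula with $X^\epsilon$ exceptions]{The Hardy--Littlewood formula for sums of two primes with $X^\epsilon$ exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume the Generalized Riemann Hypothesis, a proof of which was recently announced, and let $\epsilon>0$. We show that
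\[
\Bigl|\sum_{n<N}\Lambda(n)\Lambda(N-n)-\fS(N)N\Bigr|\le \epsilon\,\fS(N)N
\]
for all but $O_\epsilon(X^\epsilon)$ even integers $N\le X$, and we prove the corresponding result for prime pairs. The 1924 theorem of Hardy and Littlewood has $X^{1/2+\epsilon}$ in place of $X^\epsilon$.
\end{abstract}

\maketitle

\section{Introduction}

A principal reason for estimating the exponential sum
\[
S_X(\alpha):=\sum_{n<X}\Lambda(n)e(n\alpha)
\]
is the binary Goldbach problem. For even $N\le X$, the $N$th Fourier coefficient of $S_X^2$ is conjectured to be asymptotic to $\fS(N)N$, where
\[
\fS(N):=2\prod_{p>2}\Bigl(1-\frac{1}{(p-1)^2}\Bigr)\prod_{\substack{p\mid N\\ p>2}}\frac{p-1}{p-2}.
\]
By Bessel's inequality, a bound $S_X(\alpha)\ll X^{\vartheta}$ on the minor arcs shows that these arcs are negligible for all but
\begin{equation}
X^{2\vartheta-1+o(1)}
\label{eq:Classical}
\end{equation}
values of $N$. Maynard, Pandey and Radziwi\l\l{} \cite{MPR} lowered Vinogradov's exponent $\vartheta=4/5$ to $19/24$, and this is the source of the bound $X^{7/12+\epsilon}$ of Pintz and Alth\"ofer \cite{PA} for the exceptional set in Goldbach's problem. The Generalized Riemann Hypothesis for Dirichlet $L$-functions (GRH) gives $\vartheta=3/4$, and hence the bound $X^{1/2+\epsilon}$ of Hardy and Littlewood \cite{HL}. We obtain the number of exceptions that \eqref{eq:Classical} would give with full square-root cancellation.

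\begin{thrm}\label{thrm:Main}
Assume GRH, and let $\epsilon>0$. Then for all but $O_\epsilon(X^\epsilon)$ even integers $2\le N\le X$ we have
\[
\Bigl|\sum_{n<N}\Lambda(n)\Lambda(N-n)-\fS(N)N\Bigr|\le \epsilon\,\fS(N)N
\]
and
\[
\Bigl|\sum_{n\le X}\Lambda(n)\Lambda(n+N)-\fS(N)X\Bigr|\le \epsilon\,\fS(N)X.
\]
\end{thrm}

A proof of GRH, with a Lean formalization, was announced by Alp\"oge \cite{Alpoge} in November 2026, and Liu \cite[Theorem 1.1]{Liu} has given a written account. With that result Theorem \ref{thrm:Main} is unconditional. We use only the statement of GRH, and keep it as a hypothesis so that the dependence is visible.

In particular, the even integers up to $X$ which are not sums of two primes, or not differences of two primes, number $X^{o(1)}$. For sums, the best bound we know of in the literature under GRH is Goldston's $O(X^{1/2}(\log X)^3)$ \cite{Goldston}. Li and Liu \cite{LiLiu} reached the exponent $1/2$ in both problems assuming only a suitable zero-free half-plane. Theorem \ref{thrm:Main} also gives the asymptotic formula for almost all members of any set of $X^\epsilon$ even integers up to $X$. Earlier results for thin sets depend on the structure of the set; see \cite{Mikawa,PP,MRT} for short intervals and \cite{ACPP} for polynomial values.

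We do not improve the pointwise exponent $3/4$, and we do not obtain a power saving in the error term. Our proof instead gives a Type II estimate, in essentially the whole range, on average over a sparse set of shifts. The Cauchy--Schwarz inequality converts a correlation at a shift $h$ into correlations at the shifts $kh$, at the cost of a congruence condition modulo $k$. We remove this condition one prime factor of $k$ at a time, using additive combinatorics, and GRH then gives cancellation in the sum over $k$.

Several ingredients are adapted from earlier work. The first step is a relative of the shifting arguments of Vinogradov and Burgess. Removing a congruence by averaging over its modulus is in the spirit of Tao's entropy decrement argument \cite{Tao}. Lemma \ref{lmm:Spectrum} follows the treatment of large spectra by Bourgain, Glibichuk and Konyagin \cite{BGK} and the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Section 2.6]{TaoVu}, and we handle dilates as in Bukh \cite{Bukh}. The use of a box norm in Lemma \ref{lmm:Sieve} comes from the transference arguments of \cite{GreenTao,CFZ}.

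Section \ref{sec:Outline} contains a sketch of the method. The Type II estimate is Proposition \ref{prpstn:TypeII}, and its proof occupies Section \ref{sec:Proposition}. Theorem \ref{thrm:Main} then follows in Section \ref{sec:Deduction} from one application of Buchstab's identity.

\subsection*{Notation}
The parameter $x$ is always sufficiently large, and $\cL:=\log\log x$. The letters $p,m,m'$ denote primes. As usual $e(t)=e^{2\pi it}$, and $n\sim P$ stands for $P<n\le 2P$. We let $\rho_v$ be the indicator function of the positive integers with no prime factor $\le v$. For finitely supported functions on $\Z$, the symbol $*$ is additive convolution, $\|\cdot\|$ is the $\ell^2$ norm, and
\[
R_f(d):=\sum_z f(z+d)\overline{f(z)}.
\]
Given a finite set $\cE$ of integers, $\nu_k$ is the distribution of $kN$ for $N$ uniform in $\cE$, and $\E_h$ is the average over $h=N-N'$ for $N,N'$ independent and uniform in $\cE$. Thus
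\begin{equation}
\|f*\nu_k\|^2=\E_h R_f(kh).
\label{eq:Positive}
\end{equation}

\section{Outline}\label{sec:Outline}

This section is only a sketch. Suppose that the formula fails, in the same direction, for every $N$ in a set $\cE\subseteq[1,x]$ of size $x^\eta$. After Buchstab's identity has been applied and main terms have been subtracted, we need cancellation in
\[
\sum_{N\in\cE}\sum_{p\le x}\sum_P F_P(N\pm p),\qquad F_P(z)=\sum_{\substack{mn=z\\ m\sim P}}b_P(n),
\]
where $P$ runs dyadically from $x^\eta$ to nearly $x^{1/2}$. An upper bound sieve shows that each $P$ accounts for only about $1/\log x$ of the total. It is therefore enough to show that $F_{P_1}$ and $F_{P_2}$ are nearly orthogonal, after averaging over $\cE$, when $J=P_2/P_1$ is moderately large.

Their correlation at a shift $h$ is a sum over the solutions of $un-rm=h$ with $u\sim P_1$ and $m\sim P_2$. For fixed $(u,r)$ the points $(m,n)$ lie in a progression with step $(u,r)$ and length about $J$. Cauchy--Schwarz in $(u,r)$ produces pairs of points $(m,n)$ and $(m',n')=(m+ku,n+kr)$, and these satisfy
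\[
m'n-mn'=kh,\qquad m\equiv m'\Mod{k}.
\]
By \eqref{eq:Positive} we are led to the sum
\[
\sum_{k}\sum_{\chi\Mod{k}}\|F_\chi*\nu_k\|^2,\qquad F_\chi(z)=\sum_{\substack{mn=z\\ m\sim P_2}}\chi(m)b_{P_1}(n).
\]
For a fixed $\chi$ the sum over $k$ is a variance in arithmetic progressions, which GRH controls. The difficulty lies with the characters of large conductor.

For these we prove a Bessel inequality: as functions of the pair $(m,n)$, expressions of the form $\chi(m)(f*\nu_k)(mn)$ are almost orthogonal for distinct $\chi$, even when $k$ varies with $\chi$. This amounts to showing that a divisor sum over $m\sim P_2$ does not correlate with a product $(f*\nu_k)(\overline{f'*\nu_{k'}})$. Further uses of Cauchy--Schwarz would call for fourfold correlations of the divisor sum, and we can evaluate those only for $P_2<x^{1/4}$, which is too short a range for an asymptotic formula. We instead pass to a subset of $\cE$ whose large Fourier coefficients lie in few translates of a sparse approximate group. The product then essentially has sparse Fourier support, and pair correlations suffice.

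This works only when $k/k'$ is a ratio of very small integers. We therefore restrict $k$ to multiples of a product $p_1\cdots p_s$ of very small primes, and vary one $p_i$ at a time. The resulting saving is a power of $\log\log x$, so sieve weights have to be carried through the argument to avoid losing powers of $\log x$.

\section{Proof of Proposition \ref{prpstn:TypeII}}\label{sec:Proposition}

Throughout this section $\eta\in(0,1/100)$ is fixed, and implied constants may depend on $\eta$. We put
\[
w:=x^\eta,\qquad \theta:=\eta/100,\qquad J_0:=\exp(\cL^8).
\]
We use GRH in the following standard form (see \cite[Theorem 5.15]{IK}): for $\chi\Mod{q}$, $t\in\mathbb{R}$ and $V\ge2$,
\begin{equation}
\sum_{p\le V}\chi(p)p^{-it}\log p=\one_{\chi=\chi_0}\frac{V^{1-it}}{1-it}+O\Bigl(V^{1/2}\log^2\bigl(qV(|t|+2)\bigr)\Bigr).
\label{eq:GRH}
\end{equation}
We will often use the fact that a non-zero integer of size $x^{O(1)}$ has $O(1)$ prime factors larger than $w$.

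Fix a prime $Q\in[x^2,2x^2]$. For a non-empty set $\cE\subseteq[1,x]$ of integers, let
\[
\Spec_\tau(\cE):=\Bigl\{a\in\Z/Q\Z:\ \Bigl|\sum_{N\in\cE}e(aN/Q)\Bigr|\ge\tau|\cE|\Bigr\}.
\]
We write $2H=H+H$, and $l\cdot H=\{la:a\in H\}$.

\begin{lmm}[Structure in the large spectrum]\label{lmm:Spectrum}
Let $r\ge1$ be an integer, let $K:=x^{1/r}$, and let $0<\tau<1$ satisfy
\begin{equation}
(\tau/2)^{2^{r+1}}(10\log x)^{-r}\ge 1/K.
\label{eq:TauR}
\end{equation}
Let $A\subseteq\Spec_\tau(\cE)$ be non-empty. Then there is a set $B\subseteq\Spec_{1/K}(\cE)$ such that $|B-B|\le K^{O(1)}|B|$ and some translate of $B$ contains at least $K^{-O(1)}|A|$ elements of $A$. The implied constants are absolute.
\end{lmm}
\begin{proof}
Put $\tau_0=\tau$, $\tau_{i+1}=\tau_i^2/2$ and $\sigma_i=\tau_{i+1}/(10\log x)$. By \eqref{eq:TauR} we have $\tau_r\ge1/K$ and $\sigma_0\cdots\sigma_{r-1}\ge1/K$.

We construct sets $A_i\subseteq\Spec_{\tau_i}(\cE)$, beginning with $A_0=A$. Given $A_i$, there are complex numbers $c_a$ of modulus $1$ with
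\begin{equation}
\frac1{|\cE|}\sum_{N\in\cE}\Bigl|\sum_{a\in A_i}c_ae(aN/Q)\Bigr|\ge\tau_i|A_i|.
\label{eq:Dual}
\end{equation}
Applying Cauchy--Schwarz and expanding the square, we see that at least $\tau_{i+1}|A_i|^2$ pairs $a,a'\in A_i$ have $a-a'\in\Spec_{\tau_{i+1}}(\cE)$. By dyadic pigeonholing there are $t_i\ge1$ and $A_{i+1}\subseteq\Spec_{\tau_{i+1}}(\cE)$ such that every element of $A_{i+1}$ has at least $t_i$ representations as $a-a'$, and
\[
t_i|A_{i+1}|\ge\sigma_i|A_i|^2.
\]

Since $|A_r|\le x^3$, there is an $i<r$ with $|A_{i+1}|\le K^3|A_i|$. For this $i$ the number of solutions to $a_1-a_2=a_3-a_4$ in $A_i$ is at least $t_i^2|A_{i+1}|\ge K^{-5}|A_i|^3$. The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TaoVu} gives $B\subseteq A_i$ with $|B|\ge K^{-O(1)}|A_i|$ and $|B-B|\le K^{O(1)}|B|$.

Finally, suppose that a set $B'$ contains a proportion $\gamma$ of $A_{j+1}$. Then at least $\gamma\sigma_j|A_j|^2$ pairs $a,a'\in A_j$ have $a-a'\in B'$, and so some translate $B'+a'$ contains a proportion at least $\gamma\sigma_j$ of $A_j$. We apply this for $j=i-1,\dots,0$, starting from $B$.
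\end{proof}

\begin{lmm}[Choice of a subset]\label{lmm:Subset}
There is a $\delta=\delta(\eta)\in(0,\theta)$ such that every set $\cE_0\subseteq[1,x]$ of at least $x^\eta$ integers has a subset $\cE$, with $|\cE|\ge x^{2\eta/3}$, which has the following property. Let $(\tau,M)$ be either of the pairs
\begin{equation}
(x^{-\delta},\,1),\qquad\bigl(\exp(-\sqrt{\log x}),\,2\cL^{100}\bigr),
\label{eq:Pairs}
\end{equation}
and let $S:=\Spec_\tau(\cE)$. Then there is a set $H=-H\subseteq\Z/Q\Z$ containing $0$ such that
\[
|H|\le Qx^{-\eta/2},\qquad |S+H|\le x^{2\theta}|H|,
\]
and such that for all integers $1\le l,l'\le M$
\[
|l'\cdot(S+2H)-l\cdot(S+2H)+H|\le x^{4\theta}|H|.
\]
\end{lmm}
\begin{proof}
Let $r_0$ be an integer which is large in terms of $\eta$, and put $\delta:=1/(r_02^{r_0+3})$. We attach $r=r_0$ to the first pair in \eqref{eq:Pairs} and $r=\lfloor\cL^{1/2}\rfloor$ to the second. In both cases \eqref{eq:TauR} holds with $K=x^{1/r}$.

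We begin with $\cE=\cE_0$ and with $H=\{0\}$ for each of the two pairs. For each pair, let $A$ be a maximal subset of $\Spec_\tau(\cE)$ such that the translates $a+H$ with $a\in A$ are disjoint. Then $\Spec_\tau(\cE)\subseteq A+2H$. If $|A|\le x^\theta$ for both pairs, we stop.

Otherwise we take a pair with $|A|>x^\theta$, obtain $B$ from Lemma \ref{lmm:Spectrum}, and replace the set $H$ of that pair by $H+B-B$. This multiplies $|H|$ by at least $K^{-O(1)}|A|\ge x^{\theta/2}$. As in \eqref{eq:Dual}, there is a function $\mu_B$ with $|\mu_B|=\one_B/|B|$ such that
\begin{equation}
\Bigl|\sum_a\mu_B(a)e(aN/Q)\Bigr|\ge\frac1{2K}
\label{eq:MuLarge}
\end{equation}
for a proportion at least $1/(2K)$ of the $N\in\cE$. We replace $\cE$ by the set of these $N$, and repeat. Since $|H|\le x^3$, each pair is used at most $6/\theta$ times. The process therefore stops, and then $|\cE|\ge x^{\eta-O(1/r_0)}\ge x^{2\eta/3}$.

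Now fix one of the pairs. Its final set has the form $H=\sum_{i\le s}(B_i-B_i)$ with $s=O(1)$. The Pl\"unnecke--Ruzsa inequality gives $|3B_i-2B_i|\le K^{O(1)}|B_i|$, and so by Ruzsa's covering lemma $2B_i-2B_i$ is covered by $K^{O(1)}$ translates of $B_i-B_i$ (see \cite[Chapters 2 and 6]{TaoVu}). Hence $2H$ is covered by $K^{O(1)}$ translates of $H$. Using
\[
(2l)\cdot H=2\cdot(l\cdot H),\qquad (2l+1)\cdot H\subseteq 2\cdot(l\cdot H)+H,
\]
we find by induction that $l\cdot H$ is covered by $K^{O(\log 2l)}$ translates of $H$. For both pairs we have $K^{O(\log 2M)}\le x^\theta$. Since $S\subseteq A+2H$ and $|A|\le x^\theta$, this gives the two bounds involving $S$.

It remains to bound $|H|$, and we may assume that $s\ge1$. Suppose that $a$ has $R$ representations as $b_1+\dots+b_s$ with $b_i\in B_i$. Then each element of $a+H$ has at least $R$ representations as a sum of elements of the sets $2B_i-B_i$, and so $R|H|\le K^{O(1)}\prod_i|B_i|$. Thus $\mu:=\mu_{B_1}*\dots*\mu_{B_s}$ satisfies $\|\mu\|^2\le\max|\mu|\le K^{O(1)}/|H|$. By \eqref{eq:MuLarge} and Parseval's identity,
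\[
(2K)^{-2s}|\cE|\le Q\|\mu\|^2\le QK^{O(1)}/|H|.
\]
This gives $|H|\le Qx^{-\eta/2}$.
\end{proof}

For the rest of this section $\cE$ is a set provided by Lemma \ref{lmm:Subset}, and $D:=x^{\delta/20}$.

\begin{lmm}[Products of two averages]\label{lmm:Product}
Let $(\tau,M)$ be one of the pairs \eqref{eq:Pairs}, and let $x\le V\le x^{3/2}$. Let $k=ql$ and $k'=ql'$, where $q,l,l'$ are positive integers with $l,l'\le M$ and $k,k'\le V/x$. Let $f,f',\omega\ll1$ be supported on $[-V,V]$, and suppose that $R_\omega(d)\ll Vx^{-\eta/2}$ for all $d\ne0$. Then
\[
\sum_z\omega(z)\,(f*\nu_k)(z)\,\overline{(f'*\nu_{k'})(z)}\ll\tau V.
\]
\end{lmm}
\begin{proof}
All the supports are short compared with $Q$, so we may work in $\Z/Q\Z$, with $\widehat f(a)=\sum_zf(z)e(az/Q)$. Let $S$ and $H$ be as in Lemma \ref{lmm:Subset}. For $A\subseteq\Z/Q\Z$ put
\[
\Phi_A:=\frac{\one_{A+H}*\one_H}{|H|},\qquad\text{and write}\qquad\Phi_A(a)=\sum_{t\Mod{Q}}c_A(t)e(at/Q).
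\]
Then $0\le\Phi_A\le1$, and $\Phi_A$ equals $1$ on $A$ and vanishes outside $A+2H$. Moreover $c_A(0)=|A+H|/Q$, while Cauchy--Schwarz and Parseval give $\sum_t|c_A(t)|\le(|A+H|/|H|)^{1/2}$.

Define $g$ by $\widehat g(a)=\widehat f(a)\widehat{\nu_1}(ka)\Phi_S(ka)$, and define $g'$ in the same way from $f'$ and $k'$. Then
\[
\|g-f*\nu_k\|\ll\tau V^{1/2},\qquad\|g\|\ll V^{1/2},\qquad\max|g|\ll x^\theta,
\]
and likewise for $g'$. The sum in the lemma is therefore $\sum_z\omega(z)g(z)\overline{g'(z)}+O(\tau V)$.

Let $\ell=qll'$, which is invertible modulo $Q$, and let $\Omega=l'\cdot(S+2H)-l\cdot(S+2H)$. The Fourier transform of $g\overline{g'}$ is supported on those $a$ with $\ell a\in\Omega$. Hence
\begin{align*}
\Bigl|\sum_z\omega(z)g(z)\overline{g'(z)}\Bigr|^2&\le\|g\overline{g'}\|^2\cdot\frac1Q\sum_a|\widehat\omega(-a)|^2\Phi_\Omega(\ell a)\\
&\ll x^{2\theta}V\Bigl(c_\Omega(0)V+Vx^{-\eta/2}\sum_{t\ne0}|c_\Omega(t)|\Bigr)\ll V^2x^{6\theta-\eta/2}.
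\end{align*}
This is $O(\tau^2V^2)$, since $\tau\ge x^{-\theta}$.
\end{proof}

\begin{lmm}[Sieve majorant]\label{lmm:Sieve}
Let $(\log x)^{100}\le y\le\exp(\cL^9)$. There are real numbers $|\lambda_d|\le1$ with $\lambda_1=1$, supported on squarefree $d\le D$ with $\rho_y(d)=1$, such that
\[
\beta_y(n):=\sum_{d\mid n}\lambda_d,\qquad\kappa_y:=\sum_d\frac{\lambda_d}{d}
\]
have the following properties.
\begin{enumerate}[(i)]
\item $\beta_y(n)\ge0$ for all $n\in\Z$, and $\beta_y(n)\le e^{O(\cL^3)}$ for $0<|n|\le x^2$.
\item $0\le\kappa_y\ll\log y/\log x$.
\item If $x\le V\le x^{3/2}$, $1\le|k|\le V/x$, and $f\ll1$ is supported on $[-V,V]$, then
\[
\sum_n\beta_y(n)|(f*\nu_k)(n)|^2=\kappa_y\|f*\nu_k\|^2+O(Vy^{-1/5}).
\]
\end{enumerate}
\end{lmm}
Since $D<w$, we have $\beta_y(\pm n)=1$ whenever $\rho_w(n)=1$.
\begin{proof}
We use the Brun--Hooley sieve \cite{FH}. Choose $j_0$ with $\sum_{j\ge j_0}2j2^{-j}\le\delta/20$. For $j\ge j_0$ let $\mathcal{Q}_j$ be the set of primes $p>y$ with $x^{2^{-j-1}}<p\le x^{2^{-j}}$. This is empty unless $j\ll\cL$. Let $v_j(n)$ be the number of $p\in\mathcal{Q}_j$ dividing $n$, and set
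\[
\beta_y(n):=\prod_{j\ge j_0}\sum_{i=0}^{2j}(-1)^i\binom{v_j(n)}{i}=\prod_{j\ge j_0}\binom{v_j(n)-1}{2j}.
\]
This is a divisor sum of the stated shape. Claim (i) holds because $v_j(n)\le2^{j+2}$ for $0<|n|\le x^2$. Since $\sum_{p\in\mathcal{Q}_j}1/p\le1$, the $j$th factor has mean at most $\prod_{p\in\mathcal{Q}_j}(1-1/p)+1/(2j+1)!$, and (ii) follows from Mertens' theorem.

For (iii), put $\omega=\beta_y-\kappa_y$, and let $s,s',t,t'$ be independent with distribution $\nu_k$. The substitution $n=z+s+t$ gives
\[
\sum_n\omega(n)|(f*\nu_k)(n)|^2=\sum_{|z|\le2V}\E\,\omega(z+s+t)f(z+t)\overline{f(z+s)}.
\]
By Cauchy--Schwarz in $s$ and in $t$, and H\"older's inequality in $z$, the fourth power of this is
\begin{equation}
\ll V^3\,\E\sum_{|z|\le2V}\prod_{i=1}^4\omega(z+h_i),
\label{eq:Box}
\end{equation}
where $(h_1,\dots,h_4)=(s+t,s'+t,s+t',s'+t')$.

We expand the divisor sums, noting that a squarefree $l$ is the least common multiple of at most $\prod_{p\mid l}15$ quadruples. This shows that the sum over $z$ in \eqref{eq:Box} is always $O(V(\log x)^{15})$. The $h_i$ fail to be distinct with probability $O(1/|\cE|)$, so we may assume that they are distinct. Then for each $I\subseteq\{1,2,3,4\}$ we have
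\[
\sum_{|z|\le2V}\prod_{i\in I}\beta_y(z+h_i)=4V\kappa_y^{|I|}+O\Bigl(D^4+\frac{V(\log x)^{16}}{y}\Bigr).
\]
Indeed, the pairwise coprime tuples $(d_i)_{i\in I}$ give the corresponding terms of $4V\kappa_y^{|I|}$, up to $O(D^4)$ in total, and the other terms of $\kappa_y^{|I|}$ sum to $O((\log x)^4/y)$. If the $d_i$ are not pairwise coprime and the conditions $d_i\mid z+h_i$ are compatible, then their least common multiple is divisible by one of the $O(\log x)$ primes $p>y$ dividing $\prod_{i<j}(h_i-h_j)$, and such tuples contribute to the error term.

The main terms cancel in $\prod_i\omega(z+h_i)$. Thus \eqref{eq:Box} is $\ll V^4(\log x)^{16}/y\ll V^4y^{-4/5}$.
\end{proof}

In Lemmas \ref{lmm:Bessel}--\ref{lmm:Orthogonal} we take $y=\exp(\cL^9)$, and write $\beta=\beta_y$ and $\kappa=\kappa_y$. Note that $y$ exceeds any fixed power of $J_0$.

\begin{lmm}[Bessel inequality]\label{lmm:Bessel}
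Let $w\le P\le x^{1/2-\eta}$ and $x\le Y\le xJ_0$. Let $c(m,n)$ be supported on primes $m\sim P$ and integers $1\le n\le2Y/P$, with $|c(m,n)|\le\rho_w(n)$. Let $\cX$ be a set of primitive characters, and put
\[
G_\chi(z):=\sum_{mn=z}c(m,n)\chi(m).
\]
\begin{enumerate}[(i)]
\item Suppose that each $\chi\in\cX$ has conductor at most $D^2$, and is assigned a character $\chi^\dagger$ of modulus at most $D$. Then for $1\le k\le J_0^3$
\[
\sum_{\chi\in\cX}\|(\chi^\dagger G_\chi)*\nu_k\|^2\le Ye^{O(\cL^3)}.
\]
\item Suppose that each $\chi\in\cX$ has conductor at most $J_0^3$, and is assigned $k_\chi=ql_\chi\le J_0^3$, where $q$ and $l_\chi\le2\cL^{100}$ are positive integers and $q$ does not depend on $\chi$. Then
\[
\sum_{\chi\in\cX}\|G_\chi*\nu_{k_\chi}\|^2\ll\frac{Y\cL^9}{(\log x)^4}.
\]
\end{enumerate}
\end{lmm}
\begin{proof}
We treat the two parts together, taking $k_\chi=k$ in (i) and $\chi^\dagger=1$ in (ii). Let $\Sigma$ be the sum to be bounded, let $V=xJ_0^3$, and put $g_\chi=(\chi^\dagger G_\chi)*\nu_{-k_\chi}*\nu_{k_\chi}$. Then $G_\chi,g_\chi\ll1$ and $\sum_\chi\|g_\chi\|^2\le\Sigma$, and
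\[
\Sigma=\sum_{m,n}c(m,n)\sum_{\chi\in\cX}\chi(m)\chi^\dagger(mn)\overline{g_\chi(mn)}.
\]
The support of $c$ has $O(Y/(\log x)^2)$ elements, and $\beta(mn)=1$ on it. By Cauchy--Schwarz,
\begin{equation}
\Sigma^2\ll\frac{Y}{(\log x)^2}\sum_{\chi_1,\chi_2\in\cX}\ \sum_{1\le z\le4Y}\beta(z)\,\chi_1^\dagger\overline{\chi_2^\dagger}(z)\,\overline{g_{\chi_1}(z)}g_{\chi_2}(z)\sum_{m\sim P}\chi_1\overline{\chi_2}(m)\one_{m\mid z}.
\label{eq:Expanded}
\end{equation}

We first replace $\one_{m\mid z}$ by $1/m$. The difference involves the function
\[
\omega(z):=\one_{[1,4Y]}(z)\,\beta(z)\,\chi_1^\dagger\overline{\chi_2^\dagger}(z)\sum_{m\sim P}\chi_1\overline{\chi_2}(m)\Bigl(\one_{m\mid z}-\frac1m\Bigr),
\]
which is bounded by $e^{O(\cL^3)}$. Let $0<|d|\le4Y$. In $R_\omega(d)$ we expand both factors $\beta$, which gives at most $D^2$ terms. In each term we split $z$ into residue classes to a modulus $q_0\le D^4<w$ on which the divisibility conditions and the characters are constant. On each class the sum
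\[
\sum_z\Bigl(\one_{m\mid z+d}-\frac1m\Bigr)\Bigl(\one_{m'\mid z}-\frac1{m'}\Bigr)
\]
is $O(1)$ if $m\ne m'$, by the Chinese remainder theorem. If $m=m'$ it is $\ll1+(Y/q_0)(\one_{m\mid d}/m+1/m^2)$. Therefore
\[
R_\omega(d)\ll D^6P^2+D^2Y/P\ll Vx^{-\eta/2}.
\]
We apply Lemma \ref{lmm:Product}, using the first pair of \eqref{eq:Pairs} in part (i) and the second in part (ii). It shows that the replacement changes the sum over $\chi_1,\chi_2$ in \eqref{eq:Expanded} by at most $|\cX|^2\tau Ve^{O(\cL^3)}$. This is $O(Y/(\log x)^{10})$, since $|\cX|\le D^4$ in (i) and $|\cX|\le J_0^6$ in (ii).

If $\chi_1\ne\chi_2$ then $\sum_{m\sim P}\chi_1\overline{\chi_2}(m)/m\ll x^{-\eta/3}$ by \eqref{eq:GRH}, so these terms also contribute $O(Y/(\log x)^{10})$. We are left with
\[
\Sigma^2\ll\frac{Y}{(\log x)^2}\Bigl(\frac1{\log x}\sum_{\chi\in\cX}\sum_{1\le z\le4Y}\beta(z)|g_\chi(z)|^2+\frac{Y}{(\log x)^{10}}\Bigr).
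\]
By Lemma \ref{lmm:Sieve}(i) the double sum is at most $e^{O(\cL^3)}\Sigma$, which proves (i). In part (ii), Lemma \ref{lmm:Sieve}(iii) bounds it by $\kappa\Sigma+O(J_0^6Vy^{-1/5})$. Since $\kappa\ll\cL^9/\log x$, this proves (ii).
\end{proof}

\begin{lmm}[Removal of the sieve weights]\label{lmm:Removal}
Let $P$, $Y$ and $c$ be as in Lemma \ref{lmm:Bessel}, let $G(z):=\sum_{mn=z}c(m,n)$, and let $1\le k\le2J_0$. Then
\[
\E_h\sum_{m'n-mn'=kh}c(m',n)\overline{c(m,n')}\beta(m'-m)\beta(n'-n)=\kappa^2\|G*\nu_k\|^2+O(Yy^{-1/2}).
\]
\end{lmm}
\begin{proof}
The integers $m,m',n,n'$ are coprime to every $d\le D$. We expand both factors $\beta$ and detect the congruences with characters. By \eqref{eq:Positive}, the left hand side equals
\[
\sum_{d_1,d_2}\frac{\lambda_{d_1}\lambda_{d_2}}{\phi(d_1)\phi(d_2)}\sum_{\chi_1\Mod{d_1}}\ \sum_{\chi_2\Mod{d_2}}\|(\chi_2G_\psi)*\nu_k\|^2,
\]
where $\psi$ is the primitive character inducing $\chi_1\overline{\chi_2}$. Each character modulo $[d_1,d_2]$ arises from $\phi((d_1,d_2))$ pairs $(\chi_1,\chi_2)$, and $\phi(d_1)\phi(d_2)=\phi((d_1,d_2))\phi([d_1,d_2])$. We also note that for every prime $p>y$
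\begin{equation}
\sum_{\substack{d_1,d_2\\ p\mid d_1d_2}}\frac{|\lambda_{d_1}\lambda_{d_2}|}{\phi([d_1,d_2])}\le\frac3{p-1}\prod_{p'\le D}\Bigl(1+\frac3{p'-1}\Bigr)\ll\frac{(\log x)^3}{y}.
\label{eq:Weight}
\end{equation}

It follows that each non-trivial $\psi$ occurs with total weight $O((\log x)^3/y)$. For each such $\psi$ let $\psi^\dagger$ be the choice of $\chi_2$ which makes the norm largest. Lemma \ref{lmm:Bessel}(i) then shows that the non-trivial $\psi$ contribute at most $Ye^{O(\cL^3)}/y$.

If $\psi$ is trivial then $\chi_1$ and $\chi_2$ are induced by the same character modulo $(d_1,d_2)$. Since $k<y$ is coprime to $d_1d_2$, these terms sum to
\[
\sum_{d_1,d_2}\frac{\lambda_{d_1}\lambda_{d_2}}{\phi([d_1,d_2])}\,\E_h\one_{(d_1,d_2)\mid h}R_G(kh).
\]
Here $R_G\ll Y$. By \eqref{eq:Weight}, summed over $p\mid h$ when $h\ne0$, the terms with $(d_1,d_2)>1$ contribute $\ll Y(\log x)^4(1/y+1/|\cE|)$. Finally, $d/\phi(d)=1+O(\log x/y)$ whenever $\lambda_d\ne0$, and so
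\[
\sum_{(d_1,d_2)=1}\frac{\lambda_{d_1}\lambda_{d_2}}{\phi(d_1d_2)}=\kappa^2+O\Bigl(\frac{(\log x)^3}{y}\Bigr).
\]
Together with \eqref{eq:Positive}, this gives the main term.
\end{proof}

For $w\le P\le x^{1/2-\eta}$, we call a real sequence $b$ \emph{admissible for $P$} if it is supported on $(\eta^3x/P,2x/P]$, if $|b|\le\rho_w$, and if
\begin{equation}
\Bigl|\sum_{n\le V}b(n)\chi(n)\Bigr|\le\frac{x^{1-\eta/5}}{P}
\label{eq:Admissible}
\end{equation}
for all $V$ and all primitive $\chi$ of conductor at most $x$, including the trivial character.

\begin{lmm}[Variance in progressions]\label{lmm:Variance}
Let $w\le P_1\le P_2\le x^{1/2-\eta}$ with $J:=P_2/P_1\le J_0$, let $Y:=xJ$, and let $b$ be admissible for $P_1$. For $\xi\in\mathbb{R}$ put
\begin{equation}
G_{\chi,\xi}(z):=\sum_{\substack{mn=z\\ m\sim P_2}}\chi(m)e(\xi m/P_2)b(n).
\label{eq:Twisted}
\end{equation}
If $q\le2J$ and $\chi$ is a character modulo $q$, then
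\[
\sum_{1\le j\le2J/q}\|G_{\chi,\xi}*\nu_{jq}\|^2\ll(1+|\xi|)^2Y(\log x)^5.
\]
\end{lmm}
\begin{proof}
Write $G=G_{\chi,\xi}$, which is $O(1)$ and is supported on $(\eta^3Y,4Y]$. Let $K=2\lfloor2J/q\rfloor$. By positivity and \eqref{eq:Positive}, the sum in the lemma is at most $\E_h\mathcal{V}(q|h|)$, where
\[
\mathcal{V}(\ell):=\sum_{|j|<K}\Bigl(1-\frac{|j|}K\Bigr)R_G(j\ell)=\frac1K\sum_z\Bigl|\sum_{j=1}^KG(z+j\ell)\Bigr|^2.
\]
The value $h=0$ contributes $O(JY/|\cE|)$. Fix $h\ne0$, and put $\ell=q|h|$, $U=K\ell\ll Y$ and $T=Y/U$. Only $O(Y/w)$ integers in the support of $G$ share a factor with $\ell$, so the terms with $(z,\ell)>1$ contribute $O(JY/w)$. By orthogonality the other terms give
\begin{equation}
\frac1{U\phi(\ell)}\sum_{\psi\Mod{\ell}}\int_{\mathbb{R}}|S_\psi(u+U)-S_\psi(u)|^2du,\qquad S_\psi(u):=\sum_{z\le u}G(z)\psi(z).
\label{eq:ShortSums}
\end{equation}
The Dirichlet polynomial $\sum_zG(z)\psi(z)z^{-it}$ is the product of
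\[
A(\psi,t):=\sum_{m\sim P_2}\chi\psi(m)e(\xi m/P_2)m^{-it},\qquad B(\psi,t):=\sum_nb(n)\psi(n)n^{-it}.
\]

We use the device of Saffari and Vaughan \cite{SV}. Cut $(u,u+U]$ into $O(1)$ intervals of equal length $U'\le\eta^3Y/4$. By the triangle inequality, the integral in \eqref{eq:ShortSums} is
\[
\ll\frac1{U'}\int_0^{2U'}\int_{\mathbb{R}}|S_\psi(u+v)-S_\psi(u)|^2\,du\,dv.
\]
The integrand vanishes unless $u\asymp Y$. We substitute $v=u(e^\gamma-1)$, so that $0\le\gamma\ll1/T$, and apply Plancherel's identity in the form
\[
\int_0^\infty|S_\psi(e^\gamma u)-S_\psi(u)|^2\frac{du}u=\frac1{2\pi}\int_{\mathbb{R}}|A(\psi,t)B(\psi,t)|^2\frac{|e^{i\gamma t}-1|^2}{t^2}dt.
\]
This shows that \eqref{eq:ShortSums} is
\begin{equation}
\ll\frac{T}{\phi(\ell)}\sum_{\psi\Mod{\ell}}\int_{\mathbb{R}}\frac{|A(\psi,t)B(\psi,t)|^2}{(T+|t|)^2}dt.
\label{eq:Mellin}
\end{equation}

By \eqref{eq:GRH} and partial summation,
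\[
A(\psi,t)\ll(1+|\xi|)\Bigl(P_2^{1/2}\log^2(x+|t|)+\one_{\chi\psi\text{ principal}}\frac{P_2}{1+|t|}\Bigr).
\]
We have $\ell T=Y/K\gg x$. The mean value theorem \cite[Theorem 6.4]{Montgomery} therefore gives, for $T'\ge T+1$,
\[
\sum_{\psi\Mod{\ell}}\int_{-T'}^{T'}|B(\psi,t)|^2dt\ll\Bigl(\ell T'+\frac x{P_1}\Bigr)\frac x{P_1}\ll\frac{\ell T'x}{P_1}.
\]
Summing dyadically over $T'$, we see that the first term in the bound for $A$ contributes $\ll(1+|\xi|)^2Y(\log x)^4\ell/\phi(\ell)$ to \eqref{eq:Mellin}, which is acceptable.

The second term is present for only one $\psi$. Replacing this $\psi$ by the primitive character inducing it changes the partial sums of $b\psi$ by $O(x/(P_1w))$. Hence \eqref{eq:Admissible} gives $B(\psi,t)\ll(x/P_1)\min(1,(1+|t|)x^{-\eta/5})$, and the contribution to \eqref{eq:Mellin} is
\[
\ll(1+|\xi|)^2\frac{Y^2x^{-\eta/5}}{T\phi(\ell)}=(1+|\xi|)^2Y\frac{K\ell}{\phi(\ell)}x^{-\eta/5}\ll(1+|\xi|)^2Y.\qedhere
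\]
\end{proof}

Given a sequence $b_P$ which is admissible for $P$, we write
\[
F_P(z):=\sum_{\substack{mn=z\\ m\sim P}}b_P(n).
\]

\begin{lmm}[Orthogonality of different scales]\label{lmm:Orthogonal}
Let $P_1,P_2\in[w,x^{1/2-\eta}]$ satisfy $\exp(\cL^4)\le P_2/P_1\le J_0$, and let $C(h):=\sum_zF_{P_1}(z+h)F_{P_2}(z)$. Then
\[
\E_hC(h)^2\ll\frac{x^2}{\cL^{46}(\log x)^8}.
\]
\end{lmm}
\begin{proof}
Put $J=P_2/P_1$ and $Y=xJ$, and define $G_{\chi,\xi}$ by \eqref{eq:Twisted} with $b=b_{P_1}$. Let $\gamma(m,n)=b_{P_1}(n)$ for primes $m\sim P_2$, and let $\gamma$ vanish elsewhere on $\Z^2$.

Let $Z=\cL^{100}$ and $s=\lfloor\frac9{10}\log J/\log Z\rfloor\le\cL^8$. Choose disjoint sets $\cP_1,\dots,\cP_s$ of primes in $(Z,2Z]$, each of size at least $Z^{9/10}$. Let $k_0=p_1\cdots p_s$, where the $p_i\in\cP_i$ are independent and uniform. Then $k_0=J^{9/10+o(1)}$, and $k_0$ is uniformly distributed on a set of at least $J^{81/100-o(1)}$ integers.

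\textbf{Step 1: Cauchy--Schwarz.} We have
\[
C(h)=\sum_{\substack{u\sim P_1\\ u\text{ prime}}}\sum_rb_{P_2}(r)\sum_{\substack{m,n\\ un-rm=h}}\gamma(m,n).
\]
The value $h=0$ contributes $O(x^2/|\cE|)$ to $\E_hC(h)^2$. If $h\ne0$, the terms with $u\mid r$ have $u\mid h$ and contribute $O(x/w)$ to $C(h)$. For coprime $(u,r)$, the integer solutions of $un-rm=h$ form one coset of $\Z(u,r)$, and hence $k_0$ cosets of $k_0\Z(u,r)$. So the square of the inner sum is at most
\[
k_0\sum_{k_0\mid k}\ \sum_{\substack{m,n\\ un-rm=h}}\gamma(m,n)\gamma(m+ku,n+kr).
\]
This expression is non-negative for all integers $u\ge1$ and $r$, being $k_0$ times a sum of squares over cosets of $k_0\Z(u,r)$.

There are $O(x/(J(\log x)^2))$ pairs $(u,r)$ with a non-zero coefficient, and $\beta(u)\beta(r)=1$ for each of them. Fix a smooth $W\ge\one_{[1,2]}$ supported on $[1/2,3]$. Applying Cauchy--Schwarz in $(u,r)$, and averaging over $h$ and $k_0$, we obtain
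\begin{equation}
\E_hC(h)^2\ll\frac{x}{J(\log x)^2}\,\E_{k_0}k_0\sum_{k_0\mid k}T_k+x^{2-\eta/2},
\label{eq:AfterCS}
\end{equation}
where
\[
T_k:=\E_h\sum_{\substack{u,r,m,n\\ un-rm=h}}W\Bigl(\frac u{P_1}\Bigr)\beta(u)\beta(r)\gamma(m,n)\gamma(m+ku,n+kr).
\]
Here $u$ and $r$ run over all integers. We have $T_{-k}=T_k$, and $T_k=0$ for $|k|>2J$.

In $T_0$, the variables $u$ and $m$ determine $n$ modulo $m$, so there are $O(x)$ terms for each $h$. At most $x^{1/2}$ of them have $r=0$, and $\beta(0)\le D$. Thus $T_0\le xe^{O(\cL^3)}$, and $k=0$ contributes $x^2J^{-1/10+o(1)}$ to \eqref{eq:AfterCS}. This is negligible.

\textbf{Step 2: Regrouping the variables.} Let $1\le k\le2J$, and put $m'=m+ku$ and $n'=n+kr$. Then $m'n-mn'=kh$ and $k\mid m'-m$. Conversely, these two conditions imply that $k\mid n'-n$, because $(m,k)=1$, and so they recover $u$ and $r$. Since $k<y$ we have $\beta(u)=\beta(m'-m)$ and $\beta(r)=\beta(n'-n)$. Also $\gamma(m,n)\gamma(m',n')=\gamma(m',n)\gamma(m,n')$, and
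\[
\one_{k\mid m'-m}W\Bigl(\frac{m'-m}{kP_1}\Bigr)=\frac{k}{J\phi(k)}\sum_{\chi\Mod{k}}\int_{\mathbb{R}}\widehat W\Bigl(\frac{\xi k}J\Bigr)\chi(m')\overline{\chi(m)}\,e\Bigl(\frac{\xi(m'-m)}{P_2}\Bigr)d\xi,
\]
where $\widehat W(t)=\int W(v)e(-tv)dv$. We apply Lemma \ref{lmm:Removal} with $c(m,n)=\gamma(m,n)\chi(m)e(\xi m/P_2)$. Since $k/\phi(k)\ll\cL$ and $\kappa\ll\cL^9/\log x$, this gives
\[
T_k\ll\frac{\cL^{19}}{J(\log x)^2}\int_{\mathbb{R}}\sum_{\chi\Mod{k}}\frac{\|G_{\chi,\xi}*\nu_k\|^2}{(1+|\xi|k/J)^{10}}d\xi+Yy^{-1/2}.
\]
The last term contributes $O(x^2Jy^{-1/2})$ to \eqref{eq:AfterCS}, which is negligible. It therefore suffices to prove that
\begin{equation}
\E_{k_0}k_0\sum_{1\le k_1\le2J/k_0}\int_{\mathbb{R}}\sum_{\chi\Mod{k_0k_1}}\frac{\|G_{\chi,\xi}*\nu_{k_0k_1}\|^2}{(1+|\xi|k_0k_1/J)^{10}}d\xi\ll\frac{JY}{\cL^{65}(\log x)^4}.
\label{eq:Target}
\end{equation}
As the primes $m$ exceed the modulus, $G_{\chi,\xi}$ depends only on the primitive character inducing $\chi$. The greatest common divisor of the numbers $k_0k_1/p_i$ is $k_1$. Hence the conductor of $\chi$ either divides $k_1$, or fails to divide $k_0k_1/p_i$ for some $i$.

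\textbf{Step 3: Conductors dividing $k_1$.} We have $k_1\le K_1:=2J/Z^s=J^{1/10+o(1)}$. For each $k_1$ there are at most $k_1$ such characters, and they do not depend on $k_0$. We bound the average over $k_0$ by $J^{-81/100+o(1)}$ times the sum over all integers $k_0\le2J/k_1$, and apply Lemma \ref{lmm:Variance} with $q=k_1$. The contribution to \eqref{eq:Target} is at most
\[
J^{9/10-81/100+o(1)}\,Y\sum_{k_1\le K_1}k_1\Bigl(\frac{K_1}{k_1}\Bigr)^3\ll J^{2/5}Y,
\]
which is acceptable.

\textbf{Step 4: The remaining conductors.} Fix $i$ and the primes $p_j$ with $j\ne i$. In the two weights $k_0$ and $(1+|\xi|k_0k_1/J)^{-10}$ we replace $k_0$ by $k_*:=Zk_0/p_i$, and we extend the sum to all $k_1\le2J$. This costs a bounded factor, and the weights no longer depend on $p_i$. Their total mass is
\[
k_*\sum_{k_1\le2J}\int_{\mathbb{R}}\frac{d\xi}{(1+|\xi|k_*k_1/J)^{10}}\ll J\cL^8.
\]
Now fix $k_1$ and $\xi$ too, and let $q=k_0k_1/p_i$. For $p\in\cP_i$ let $\cX_p$ be the set of primitive characters whose conductor divides $qp$ but does not divide $q$. The sets $\cX_p$ are pairwise disjoint. Lemma \ref{lmm:Bessel}(ii), applied to their union, gives
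\[
\frac1{|\cP_i|}\sum_{p\in\cP_i}\sum_{\chi\in\cX_p}\|G_{\chi,\xi}*\nu_{qp}\|^2\ll\frac{Y}{\cL^{81}(\log x)^4}.
\]
Multiplying by $J\cL^8$ and summing over the $s\le\cL^8$ values of $i$, we obtain \eqref{eq:Target}.
\end{proof}

\begin{prpstn}\label{prpstn:TypeII}
Assume GRH. For each $P=2^iw\le x^{1/2-\eta}$ with $i\ge0$, let $b_P$ be admissible for $P$, and put $F:=\sum_PF_P$. Then every set $\cE_0\subseteq[1,x]$ of at least $x^\eta$ integers has a non-empty subset $\cE$ such that, for either choice of sign,
\[
\sum_{p\le x}\Bigl|\frac1{|\cE|}\sum_{N\in\cE}F(N\pm p)\Bigr|\ll\frac{x}{\cL(\log x)^2}.
\]
\end{prpstn}
\begin{proof}
We take $\cE$ from Lemma \ref{lmm:Subset}. The function $F$ is $O(1)$ and is supported on $[1,4x]$, and the inner average is $(F*\nu_{-1})(\pm p)$.

We first consider a single $P$. Let $0<|h|<x$. For distinct primes $m,m'\sim P$, the solutions of $mn-m'n'=h$ in the relevant range are $(n_0+jm',n_0'+jm)$, where $j$ lies in an interval of length $O(x/P^2)$. Since $x/P^2\ge w^2$, the upper bound sieve \cite[Theorem 2.2]{HR} shows that
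\[
\ll\frac{|h|}{\phi(|h|)}\cdot\frac{x}{P^2(\log x)^2}
\]
of them have $\rho_w(nn')=1$. The terms of $R_{F_P}(h)$ with $m=m'$ have $m\mid h$ and contribute $O(x/w)$. Thus $R_{F_P}(h)\ll x\cL/(\log x)^4$. As $h=0$ has probability $1/|\cE|$, we deduce that
\begin{equation}
\|F_P*\nu_{-1}\|^2\ll\frac{x\cL}{(\log x)^4}.
\label{eq:OneScale}
\end{equation}

Let $A=\lceil\cL^4/\log2\rceil$ and $T=\lfloor\cL^4/2\rfloor$. Split the exponents $i$ into blocks of $AT$ consecutive integers, and split each block into residue classes modulo $A$. This gives $O(\log x/T)$ groups of at most $T$ scales, and any two scales in a group satisfy the hypothesis of Lemma \ref{lmm:Orthogonal}. The inner product of $F_{P_1}*\nu_{-1}$ and $F_{P_2}*\nu_{-1}$ is $\E_hC(h)$, which that lemma bounds by $O(x\cL^{-23}(\log x)^{-4})$. With \eqref{eq:OneScale}, this shows that the sum over a group has squared norm $O(Tx\cL/(\log x)^4)$. By the triangle inequality,
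\[
\|F*\nu_{-1}\|^2\ll\Bigl(\frac{\log x}T\Bigr)^2\frac{Tx\cL}{(\log x)^4}\ll\frac{x}{\cL^3(\log x)^2}.
\]

The primes $p\le w$ contribute $O(w)$ to the sum in the proposition. For the others we use Cauchy--Schwarz and Lemma \ref{lmm:Sieve}, this time with $y=(\log x)^{100}$. This gives
\begin{align*}
\Bigl(\sum_{w<p\le x}|(F*\nu_{-1})(\pm p)|\Bigr)^2&\ll\frac x{\log x}\sum_n\beta_y(n)|(F*\nu_{-1})(n)|^2\\
&\ll\frac x{\log x}\Bigl(\frac{\cL}{\log x}\cdot\frac{x}{\cL^3(\log x)^2}+\frac{x}{(\log x)^{20}}\Bigr),
\end{align*}
and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thrm:Main}}\label{sec:Deduction}

We may assume that $\epsilon<1/10$. Let $\eta=(\epsilon/10)^2$ and $w=x^\eta$. In this section implied constants are absolute unless indicated otherwise, and $x$ is large in terms of $\epsilon$.

We treat the two problems together. For even $N\in[2,x]$, let $I_N=[1,N)$ in the case of sums and $I_N=(N,N+x]$ in the case of differences. Let $\Lambda'$ be the restriction of $\Lambda$ to the primes, and put
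\[
A_N(f):=\sum_{n\in I_N}f(n)\Lambda'(|n-N|),\qquad M_N(f):=\fS(N)\sum_{n\in I_N}f(n),\qquad\Delta_N:=A_N-M_N.
\]
Note that $1\le\fS(N)\ll\cL$. We need two standard sieve estimates.

\begin{lmm}[Upper bound and Type I estimate]\label{lmm:TypeI}
The following hold uniformly for even $N\in[2,x]$.
\begin{enumerate}[(i)]
\item Let $d$ be a product of at most two primes larger than $w$, let $x^{1/4}\le V\le2x/d$ and $w\le v\le x^{1/10}$. Let $f$ be the indicator function of $\{dn:n\le V,\ \rho_v(n)=1\}$. Then
\[
A_N(f)+M_N(f)\ll\frac{\fS(N)V}{\log v}.
\]
\item Let $d$ be $1$, or a prime in $(w,x^{1/2}]$ not dividing $N$. Let $I\subseteq I_N$ be an interval, and let $f(n)=\rho_w(n)\one_{d\mid n}\one_I(n)$. Then, assuming GRH,
\[
\Delta_N(f)\ll e^{-1/\sqrt\eta}\,\frac{\fS(N)|I|}{d\log w}+x^{1/2+2\sqrt\eta}.
\]
\end{enumerate}
\end{lmm}
\begin{proof}
Part (i) is the upper bound sieve \cite[Theorem 2.2]{HR}, applied to the form $n$ and to the pair of forms $n$, $dn-N$. (If $(d,N)>1$ then $|dn-N|$ is prime for $O(1)$ values of $n$.)

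For (ii), let $l\le x^{\sqrt\eta}$ be squarefree and composed of primes $p\le w$. By \eqref{eq:GRH},
\[
\sum_{\substack{n\in I\\ dl\mid n}}\Lambda'(|n-N|)=\one_{(l,N)=1}\frac{|I|}{\phi(d)\phi(l)}+O(x^{1/2}(\log x)^2).
\]
The fundamental lemma \cite[Lemma 6.3]{IK}, with level $x^{\sqrt\eta}$, now gives
\begin{align*}
A_N(f)&=\bigl(1+O(e^{-1/\sqrt\eta})\bigr)\frac{|I|}{\phi(d)}\prod_{\substack{p\le w\\ p\nmid N}}\Bigl(1-\frac1{p-1}\Bigr)+O(x^{1/2+2\sqrt\eta}),\\
M_N(f)&=\bigl(1+O(e^{-1/\sqrt\eta})\bigr)\frac{|I|}{d}\,\fS(N)\prod_{p\le w}\Bigl(1-\frac1p\Bigr)+O(x^{2\sqrt\eta}).
\end{align*}
The first product is $(1+o(1))\fS(N)$ times the second, and $\phi(d)=(1+o(1))d$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Main}]
Let $z_0$ be the largest number of the form $2^iw$ not exceeding $x^{1/2-\epsilon}$, and let $P$ run over $w,2w,\dots,z_0/2$. We call a quantity \emph{acceptable} if it is $O(\epsilon\,\fS(N)x/\log x)$.

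\textbf{Step 1: The coefficients.} Cut $(\eta^3x/P,2x/P]$ into $\lceil x^{\eta/4}\rceil$ intervals of equal length. On this range write
\[
\rho_{2P}(n)=b_P(n)+t_P(n)\rho_w(n),
\]
where $t_P\in[0,1]$ is constant on each interval, and is chosen so that $b_P$ sums to zero on each interval. Set $b_P=0$ outside this range. Then $|b_P|\le\rho_w$, and \eqref{eq:Admissible} holds for the trivial character.

Let $\chi$ be a non-principal character of modulus at most $x$, and let $v\ge w$ and $V\le2x/P$. Write each $n>1$ as $n'p$, where $p$ is its largest prime factor, and sum over $p$ using \eqref{eq:GRH}. This gives
\[
\sum_{n\le V}\rho_v(n)\chi(n)\ll1+\sum_{n'\le V/w}\Bigl(\frac V{n'}\Bigr)^{1/2}(\log x)^2\ll\frac{x^{1-\eta/2}(\log x)^2}{P}.
\]
Summing over the intervals, we obtain \eqref{eq:Admissible} for $\chi$. Thus $b_P$ is admissible for $P$. Let $F=\sum_PF_P$ be as in Proposition \ref{prpstn:TypeII}, taking $b_P=0$ for $P\ge z_0$. Note that $F$ does not depend on $N$.

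\textbf{Step 2: Buchstab's identity.} Let $\one_{\mathbb{P}}$ be the indicator function of the primes. We sort the integers with $\rho_w(n)=1$ by the dyadic range of their least prime factor. For $2\eta^3x<n\le2x$ this gives
\begin{equation}
\one_{\mathbb{P}}(n)+F(n)=\rho_w(n)\Bigl(1-\sum_P\sum_{\substack{p\sim P\\ p\mid n}}t_P(n/p)\Bigr)-f_1(n)-f_2(n).
\label{eq:Buchstab}
\end{equation}
Here $f_1$ is the indicator function of the products of two primes larger than $z_0$. The function $f_2$ is the indicator function of those $n$ whose two smallest prime factors, counted with multiplicity, lie in the same range $(P,2P]$. We apply $\Delta_N$ to each term on the right, restricted to $n>2\eta^3x$.

For the first term we use Lemma \ref{lmm:TypeI}(ii), with $d=1$ and with $d=p$, on each interval where $t_P(n/p)$ is constant. The $O(1/\eta)$ primes $p>w$ dividing $N$ contribute $O(x^{1-\eta/2})$, and the rest contribute
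\[
\ll\frac{e^{-1/\sqrt\eta}\log(1/\eta)}{\eta}\cdot\frac{\fS(N)x}{\log x}+z_0x^{1/2+3\sqrt\eta}.
\]
This is acceptable.

For $f_1$ we use Lemma \ref{lmm:TypeI}(i) with $d$ the smaller prime factor and $v=x^{1/10}$. The contribution is acceptable, since $\sum_{z_0<p\le\sqrt{2x}}1/p\ll\epsilon$.

If $f_2(n)=1$ then $n=pp'n'$ with $p,p'\sim P$. We have $n'>1$ because $n>z_0^2$. Hence $n'>P$, and so $P^3\le2x$. Lemma \ref{lmm:TypeI}(i) with $d=pp'$ and $v=w$ bounds the contribution of $f_2$ by
\[
\ll\frac{\fS(N)x}{\log w}\sum_P\Bigl(\sum_{p\sim P}\frac1p\Bigr)^2\ll_\eta\frac{\fS(N)x}{(\log x)^2},
\]
which is acceptable.

For $w<n\le2\eta^3x$ the left hand side of \eqref{eq:Buchstab} is $O(\rho_w(n)/\eta)$. By Lemma \ref{lmm:TypeI}(i) with $d=1$, the range $n\le2\eta^3x$ therefore contributes $O(\eta\,\fS(N)x/\log x)$ to $\Delta_N(\one_{\mathbb{P}}+F)$. Lastly, $M_N(F)\ll x^{1-\eta/6}$ by \eqref{eq:Admissible}. We conclude that there is an absolute constant $C$ such that, for every even $N\in[2,x]$,
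\begin{equation}
|\Delta_N(\one_{\mathbb{P}})+A_N(F)|\le C\epsilon\frac{\fS(N)x}{\log x}.
\label{eq:Reduced}
\end{equation}

\textbf{Step 3: Counting the exceptions.} Suppose that $A_N(F)>\epsilon x/\log x$ for at least $x^\eta$ even integers $N\in[2,x]$. Let $\cE_0$ be the set of these, and let $\cE$ be the subset given by Proposition \ref{prpstn:TypeII}. We have $A_N(F)=\sum_{p\le x}F(N\pm p)\log p$, with the minus sign for sums and the plus sign for differences. Hence
\[
\frac{\epsilon x}{\log x}<\frac1{|\cE|}\sum_{N\in\cE}A_N(F)\ll_\eta\frac{x}{\cL\log x},
\]
which is false for large $x$. The same argument applies to $-A_N(F)$. By \eqref{eq:Reduced}, $\Delta_N(\one_{\mathbb{P}})$ is therefore acceptable for all but $2x^\eta$ even integers $N\in[2,x]$.

Discarding proper prime powers and the terms with $n\le x/(\log x)^3$, and using Lemma \ref{lmm:TypeI}(i), we see that
\[
\sum_{n\in I_N}\Lambda(n)\Lambda(|n-N|)=A_N(\one_{\mathbb{P}})\log x+o(\fS(N)x).
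\]
The prime number theorem gives $M_N(\one_{\mathbb{P}})\log x=\fS(N)(|I_N|+o(x))$. Thus, with at most $2x^\eta$ exceptions,
\[
\sum_{n\in I_N}\Lambda(n)\Lambda(|n-N|)=\fS(N)\bigl(|I_N|+O(\epsilon x)\bigr).
\]
For differences we take $x=X$. For sums we apply this to $N\in(x/2,x]$ with $x=X,X/2,X/4,\dots$, which leaves $O_\epsilon(X^\eta)$ exceptions in total. Since $\eta<\epsilon$, the theorem follows on replacing $\epsilon$ by a small absolute multiple of itself.
\end{proof}

\end{document}
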